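\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref,a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Rt}{\tilde{\mathbb{R}}}
\newcommand{\Pin}{\mathrm{Pin}(2)}
\newcommand{\SWF}{\mathrm{SWF}}
\newcommand{\Th}{\Theta^3_{\mathbb{Z}}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\begin{abstract}
We construct a homomorphism from the three-dimensional homology cobordism group to the integers whose reduction modulo $2$ is the Rokhlin invariant. This solves a problem posed by Manolescu. The homomorphism is extracted from the mod $2$ $K$-theory of the $\Pin$-equivariant Seiberg-Witten Floer spectrum. It extends to all spin rational homology spheres, and on Seifert homology spheres it equals the Neumann-Siebenmann invariant.
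\end{abstract}

\title{Mod $2$ $K$-theory and an integral lift of the Rokhlin homomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In \cite{Man1}, Manolescu associated to each rational homology three-sphere $Y$ with a spin structure $\s$ a stable homotopy type $\SWF(Y,\s)$, equivariant for the group $\Pin\subset\HH$ generated by the unit complex numbers and $j$. It remembers the Rokhlin invariant
\begin{equation*}
\mu(Y,\s)=\mathrm{sign}(W)/8\in\mathbb{Q}/2\Z,
\end{equation*}
where $W$ is a spin four-manifold bounded by $(Y,\s)$. The link between the two persists for arbitrary three-manifolds: by a theorem of Lin \cite{Lin1}, the Rokhlin invariants and the triple cup product determine the reducible part of $\Pin$-monopole Floer homology. For integral homology spheres, $\mu$ is a homomorphism from the homology cobordism group $\Th$ to $\Z/2\Z$, and this homomorphism governs the triangulability of high-dimensional manifolds (\cite{GS}, \cite{Mat}).

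\medskip
One would like an integer invariant of homology spheres which lifts $\mu$, is additive, and is invariant under homology cobordism. Any two of these properties can be had. The Casson invariant has the first two. The homomorphisms of \cite{Fro}, \cite{OS} and \cite{DHST} have the last two. Manolescu's invariants $\alpha,\beta,\gamma$, with which he disproved the Triangulation conjecture \cite{Man1}, have the first and the last. The Neumann-Siebenmann invariant $\bar\mu$ (\cite{Neu}, \cite{Sie}) is only defined for plumbed manifolds; Dai and Stoffregen \cite{DS} proved that it has all three properties on the subgroup generated by almost-rational plumbings. The problem of finding such an invariant on all of $\Th$ is singled out in Manolescu's ICM address \cite[Section 3]{Man3}. Our main theorem solves it.

\begin{thm}\label{main}
There is a homomorphism $\nu:\Th\rightarrow\Z$ whose reduction modulo $2$ is the Rokhlin homomorphism. More generally, to each spin rational homology sphere one can associate a number $\nu(Y,\s)\in\frac18\Z$ such that:
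\begin{itemize}
\item $\nu(Y,\s)\equiv\mu(Y,\s)$ modulo $2\Z$;
\item $\nu$ is additive under connected sums;
\item $\nu$ is invariant under spin rational homology cobordisms.
\end{itemize}
\end{thm}

In particular $8\nu$ is an integral lift of the $\Z/16\Z$-valued Rokhlin homomorphism on the cobordism group of $\Z/2\Z$-homology spheres. The construction is explicit, and it recovers the classical lift in the case treated in \cite{DS}.

\begin{prop}\label{seifert}
If $Y$ is an almost-rational plumbed rational homology sphere, for example a Seifert homology sphere, then $\nu(Y,\s)=\bar\mu(Y,\s)$.
\end{prop}

Theorem \ref{main} has the following consequences.

\begin{cor}\label{conseq}
\leavevmode
\begin{enumerate}
\item $\Th$ is the direct sum of the infinite cyclic group generated by the Poincar\'e sphere and a subgroup on which $\mu$ vanishes.
\item A class in $\Th$ with $\mu=1$ has infinite order, and is divisible by only finitely many integers, even modulo torsion.
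\item Let $M$ be a topological manifold without boundary of dimension at least six, or a closed one of dimension five. Then $M$ is triangulable if and only if its Kirby-Siebenmann class lifts to $H^4(M;\Z)$.
\end{enumerate}
\end{cor}

The statements on torsion and on triangulations were anticipated in \cite{Man3} as consequences of an integral lift; see also \cite[Question 1]{Lin2}. Since $\Th$ is not finitely generated, excluding torsion with $\mu=1$ would not by itself produce a lift, as the surjection $\Z[1/3]\rightarrow\Z/2\Z$ shows.

\medskip
Here is the idea of the construction. Let $X$ be a space representing $\SWF(Y,\s)$, and let $V$ be its non-equivariant $K$-theory with mod $2$ coefficients. The circle action gives a spectral sequence $A$ on $V$ in which a single class survives. It also gives an additive number $m(X)$ of Fr\o yshov type, which would lead to a lift of $\mu$ if it were always even. To correct its parity we construct a second spectral sequence $B$ on $V$, and follow the surviving class along the differentials of $B$ and $A$ alternately. This produces a finite zigzag. We let $\varphi(X)$ be the signed sum of the lengths of the differentials of $A$ which occur in it, and prove that $\varphi$ is additive and that
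\begin{equation*}
m(X)\equiv\varphi(X)\pmod 2.
\end{equation*}
The idea of obtaining homomorphisms from such zigzags is due to Dai, Hom, Stoffregen and Truong (\cite{DHST}, \cite{DHST2}), who work in Heegaard Floer homology. What is new here is the spectral sequence $B$ and the congruence.

Two features of mod $2$ $K$-theory, both absent in ordinary cohomology, are responsible for the congruence. First, $j$ acts on the Euler class of the circle by $U\mapsto U+U^2+\cdots$, so that a suitable trace of $j$ on the zigzag detects the parity of $m+\varphi$. Second, the differential $d_2U=Q^3$, which accounts for the relation $Q^3=0$ in the cohomology of $B\Pin$ (compare the non-formality results of \cite{Lin2}), becomes
\begin{equation*}
d_2U=Q(Q+U)^2.
\end{equation*}
We build $B$ at the double root $U=Q$, and this forces the relevant term of the trace to vanish. Integral $K$-theory was applied to $\SWF$ for a different purpose in \cite{Man2}. The gauge theory we need is contained in \cite{Man1}, \cite{Sto1} and \cite{Sto2}, except that Proposition \ref{seifert} also relies on \cite{DSS}.

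\medskip
\textit{Plan of the paper.} Section \ref{Ktheory} constructs the two spectral sequences and proves the vanishing theorem for traces. Section \ref{pairs} contains the linear algebra which produces the zigzag. Theorem \ref{main} and Corollary \ref{conseq} are proved in Section \ref{applications}, and Section \ref{examples} is devoted to computations, including Proposition \ref{seifert}.

\vspace{0.5cm}
\section{Mod $2$ $K$-theory and a vanishing theorem for traces}\label{Ktheory}

Throughout, $\F$ is the field with two elements, and we write
\begin{equation*}
Z=\{\pm1\}\subset T=S^1\subset G=\Pin.
\end{equation*}
The sign representation of $G/T$ is denoted by $\Rt$. A \textit{finite $H$-spectrum} is an object of the $H$-equivariant Spanier-Whitehead category, and $DX$ is the dual of $X$; see \cite{LMS} for duality, transfers and traces in this setting.

\vspace{0.3cm}
\textbf{Borel $K$-theory. }Let $K$ be complex $K$-theory with mod $2$ coefficients, graded by $\Z/2\Z$ through Bott periodicity. It has an associative product, compatible with that of integral $K$-theory, for which the K\"unneth formula holds. The Bockstein $Q_0$ is an odd derivation of square zero, and
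\begin{equation*}
xy+yx=Q_0(x)Q_0(y),
\end{equation*}
see \cite{AT} and \cite{Wur}. For a finite $H$-spectrum $X$ we put
\begin{equation*}
V(X)=K^*(X),\qquad K_H^*(X)=K^*(EH_+\wedge_HX).
\end{equation*}
Elements and linear maps are \textit{not} assumed homogeneous unless we say so. If $\theta$ is the standard character of $T$ and $U=1+\theta$, then
\begin{equation*}
K^*(BT)=\F[[U]],\qquad K^*(BZ)=\F[U]/U^2.
\end{equation*}
Inversion in $T$ acts by $U\mapsto\bar U=\theta^{-1}U$.

Let $\cK_H$ be the category whose objects are finite $H$-spectra, with
\begin{equation*}
\cK_H(X,X')=K_H^*(X'\wedge DX).
\end{equation*}
Composition is multiplication followed by pullback along a coevaluation map $S^0\rightarrow DX'\wedge X'$. In the same way a morphism from $X$ to $X'$ induces a map $K_H^*(X)\rightarrow K_H^*(X')$. A stable $H$-map $X'\rightarrow X$ defines such a morphism, and morphisms can be restricted to subgroups. For the trivial group, $\cK_1(X,X')=\Hom(V(X),V(X'))$. A morphism of $\cK_H$ which is bijective on $V$ is an isomorphism: by the K\"unneth formula and induction over the skeleta of $BH$, it is bijective on every $\cK_H(X'',-)$.

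Pulling back along the coevaluation defines a trace $\tr_H:\cK_H(X,X)\rightarrow K^*(BH)$. When $H$ is $Z$ or trivial the target is even, so that
\begin{equation*}
\tr_H(fg)+\tr_H(gf)=\tr_H(Q_0f\cdot Q_0g)=Q_0\tr_H(f\cdot Q_0g)=0.
\end{equation*}
It follows that $\tr_1$ is the usual trace. The transfer $\ind:V(X)\rightarrow K_Z^*(X)$ satisfies Frobenius reciprocity, and $\ind(1)=1+\theta=U$ for $X=S^0$. Hence
\begin{equation}\label{transfer}
\tr_Z(\ind y)=U\tr(y)\quad\text{for }y\in\End V(X).
\end{equation}
The trace of a stable $Z$-map $h:X\rightarrow X$ comes from the Burnside ring of $Z$, where it is determined by the Lefschetz numbers $L(h)$ and $L(h^Z)$ of $h$ and of its restriction to the fixed points. Thus
\begin{equation}\label{burnside}
\tr_Z(h)=L(h^Z)+\frac{L(h)-L(h^Z)}{2}\,U.
\end{equation}

\vspace{0.3cm}
\textbf{The circle action. }It will be convenient to allow one more differential after the usual end of a spectral sequence.

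\begin{defn}
A \textit{spectral sequence on} a finite-dimensional vector space $V$ consists of subquotients $E_r$ of $V$ with square-zero endomorphisms $d_r$, for $r=1,2,\dots,\infty$, such that $E_1=V$, $E_{r+1}=H(E_r,d_r)$ for finite $r$, and $E_\infty=E_r$ for large $r$. Its \textit{limit} is $E_*=H(E_\infty,d_\infty)$. A \textit{morphism} is a linear map which induces chain maps on all the pages.
\end{defn}

For a finite $T$-spectrum $X$, the $\F[[U]]$-module $K_T^*(X)$ is finitely generated. The Gysin sequence
\begin{equation*}
\cdots\longrightarrow K_T^*(X)\stackrel{U}{\longrightarrow}K_T^*(X)\longrightarrow V(X)\longrightarrow\cdots
\end{equation*}
is an exact couple, and it gives a spectral sequence $A=(A_r,a_r)$ on $V(X)$. We set $a_\infty=0$. The permanent cycles are the classes which lift to $K_T^*(X)$, and
\begin{equation*}
A_*=(K_T^*(X)/\text{torsion})/U.
\end{equation*}
This is a reindexing of the spectral sequence obtained by filtering $ET$ by the spheres $S(\C^n)$. Hence the $a_r$ are odd, and they obey the Leibniz rule on $V(X\wedge X')=V(X)\otimes V(X')$. The first differential $a_1$ is the action of the fundamental class of $T$, which we denote by $\sigma$. For $X=S(\C^\ell)_+$ we have $K_T^*(X)=\F[U]/U^\ell$, and $V(X)$ has two generators, which are cancelled by $a_\ell$.

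\begin{lemma}\label{circle}
Let $X$ be a finite $T$-spectrum.
\begin{enumerate}
\item $X$ is isomorphic in $\cK_T$ to a wedge of suspensions of $S^0$ and of spaces $S(\C^\ell)_+$.
\item Every endomorphism of the spectral sequence $A$ on $V(X)$ lifts to $\cK_T(X,X)$.
\item The following sequence is exact:
\begin{equation*}
V(X)\stackrel{\sigma}{\longrightarrow}V(X)\stackrel{\ind}{\longrightarrow}K_Z^*(X)\longrightarrow V(X)\stackrel{\sigma}{\longrightarrow}V(X).
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Split $K_T^*(X)$ into cyclic modules with homogeneous generators. Each generator is a morphism from a sphere to $X$. If it is killed by $U^\ell$, this morphism factors through a suspension of $S(\C^\ell)_+$, by the cofibration $S(\C^\ell)_+\rightarrow S^0\rightarrow(\C^\ell)^+$ and the Thom isomorphism. The sum of these morphisms is bijective on $K_T^*$, hence on $V$. This proves (1).

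By the Leibniz rule, the pages for $X\wedge DX$ are the spaces $\End(A_r)$ with the differentials $[a_r,-]$. An endomorphism of $A$ is therefore a permanent cycle, which proves (2).

It suffices to check (3) for the spaces in (1). For $S^0$ it says that $\ind(1)=U$. For $\ell\geq2$ the Euler class $U^\ell$ vanishes in $K^*(BZ)$, so $S(\C^\ell)_+$ is isomorphic in $\cK_Z$ to a wedge of two spheres; as $\sigma=0$, we are back to the first case. For $\ell=1$ we are dealing with the double cover $T\rightarrow T/Z$. Restriction is bijective in even degree and zero in odd degree, the opposite holds for the transfer, and $\sigma$ maps the odd generator to the even one.
\end{proof}

By (3) and Frobenius reciprocity, the kernel of $\cK_Z(X,X)\rightarrow\End V(X)$ is an ideal of square zero.

\vspace{0.3cm}
\textbf{The $\Pin$-action. }If $X$ is a finite $G$-spectrum, $V(X)$ is a module over the Hopf algebra
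\begin{equation*}
\Lambda=K_*(G)=\F[\omega,\sigma]/(\omega^2,\sigma^2),\qquad\omega=1+j,
\end{equation*}
in which $j$ is group-like and $\sigma$ is primitive. The invariant elements of $V(X'\wedge DX)$ are the $\Lambda$-linear maps. Since $j$ acts semilinearly on $K_T^*(X)$ and $\bar U\equiv U$ modulo $U^2$, the operator $\omega$ is an endomorphism of the spectral sequence $A$.

For a finite-dimensional $\Lambda$-module $M$, not necessarily graded, $H^*(M)=\Ext_\Lambda^*(\F,M)$ is the homology of $M[Q,U]$ with the differential $Q\omega+U\sigma$. Here $Q$ and $U$ have cohomological degree one, and $H^*(\F)=\F[Q,U]$. As an algebra, $\Lambda$ is the group algebra of the Klein four-group, so its indecomposable modules are known \cite[Section 4.3]{Ben}. They are:
\begin{itemize}
\item the free module $\Lambda$;
\item the syzygies $\Omega^n\F$ for $n\in\Z$, which are zigzags of dimension $2|n|+1$;
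\item for each power $p(Q,U)$ of an irreducible homogeneous polynomial, a module $M_p$ whose cohomology is $\F[Q,U]/(p)$ in high degrees.
\end{itemize}
Put $u=U/Q$, and define
\begin{equation*}
\cE(M)=H(M[u],\omega+u\sigma),\qquad\cL(M)=\cE(M)/\text{torsion},\qquad F(M)=\cL(M)/(u+1).
\end{equation*}
Thus $\cE(M)$ is the part of cohomological degree zero of $H^*(M)[Q^{-1}]$, and $\cL(M)$ is a free $\F[u]$-module.

\begin{lemma}\label{monoidal}
The cup product is an isomorphism $\cL(M)\otimes_{\F[u]}\cL(M')\rightarrow\cL(M\otimes M')$. Hence $\cL$ and $F$ are symmetric monoidal functors.
\end{lemma}

\begin{proof}
The functor $\cE$ vanishes on free modules and takes short exact sequences to exact triangles. The product $\cE(M)\otimes\cE(M')\rightarrow\cE(M\otimes M')$ is bijective for $M=\F$, hence for $M=\Omega^n\F$. By the five lemma it is bijective for every $M$ after tensoring with $\F(u)$. For the remaining indecomposables $\cE(M)$ is torsion, so that $\cL(M)$ and $\cL(M\otimes M')$ both vanish.
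\end{proof}

Now filter $EG$ by the joins $P_n$ of $n+1$ copies of $G$. Each inclusion $P_{n-1}\subset P_n$ is null-homotopic, and the groups $C_n=K_*(P_n,P_{n-1})$ form a free resolution of $\F$ over $\Lambda$. We obtain the Rothenberg-Steenrod spectral sequence \cite{RS} for $K_G^*(X)$, with
\begin{equation*}
E_1^n=K_G^*(X\wedge P_n/P_{n-1})=\Hom_\Lambda(C_n,V(X)),\qquad E_2=H^*(V(X)).
\end{equation*}
It is natural for morphisms in $\cK_G$, and it is multiplicative, with the cup product on $E_2$. (The failure of commutativity plays no role, because $Q_0$ vanishes on $K^*(P_n,P_{n-1})$.) In the total $\Z/2\Z$-grading, $Q$ is odd, $U$ is even and the differentials are odd.

\begin{lemma}\label{d2}
For $X=S^0$ we have $d_2Q=0$ and $d_2U=Q^3+QU^2$.
\end{lemma}

\begin{proof}
The class $Q$ comes from the spectral sequence of $G/T$, whose $E_2$-page is $\F[Q]$. Hence $d_2Q=0$ by parity, and $d_3Q$ is a multiple of $Q^4$. Again by parity, $d_2U=c_1Q^3+c_2QU^2$.

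The same spectral sequence exists for the connective cover of $K$, whose coefficient ring is $\F[v]$, and there $d_2U=c_1Q^3+c_2vQU^2$. Passing to ordinary cohomology sets $v=0$. Since $Q^3$ vanishes in $H^*(BG;\F)$ (see \cite{Man1}), we must have $c_1=1$.

Suppose that $c_2=0$. Then $E_3=\F[Q,U^2]/Q^3$ and $d_3Q=0$, so $Q^2U^2$ is never a boundary. Consider the classes $w=1-\Rt\otimes\C$ and $z=2-\HH$ in $K^0(BG)$. The first comes from $\mathbb{R}P^\infty$ and is detected by $Q^2$. The second restricts to $\theta^{-1}U^2$ on $BT$, so it is detected by $U^2$ or by $U^2+Q^2$. Hence $wz\neq0$. But $\Rt\otimes\HH\cong\HH$ gives $wz=2w=0$, a contradiction.
\end{proof}

For a finite $G$-spectrum $X$, the operator $\nabla=Q^{-2}d_2$ on $\cE(V(X))$ thus has square zero and satisfies
\begin{equation}\label{connection}
\nabla(px)=p\,\nabla x+(u+1)^2\,p'x\quad\text{for }p\in\F[u].
\end{equation}
It commutes with multiplication by squares, so it preserves torsion and acts on $\cL(V(X))$. By (\ref{connection}) it induces a square-zero operator
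\begin{equation*}
\partial:F(V(X))\rightarrow F(V(X)),
\end{equation*}
which is natural and obeys the Leibniz rule.

\begin{defn}
The spectral sequence $B=(B_r,b_r)$ on $V(X)$ is obtained by filtering the complex $(V(X)[u],\omega+u\sigma)$ by powers of $u+1$, so that
\begin{equation*}
b_1=\psi:=\omega+\sigma,\qquad B_\infty=F(V(X)),
\end{equation*}
and by setting $b_\infty=\partial$.
\end{defn}

The differentials $b_r$ with $r$ finite depend only on the $\Lambda$-module structure. A summand $\F[u]/(u+1)^k$ of $\cE$ corresponds to a non-zero $b_{k+1}$.

\vspace{0.3cm}
\textbf{The vanishing theorem. }The next lemma is the reason for introducing $\partial$.

\begin{lemma}\label{residue}
Let $e$ be a $\Lambda$-linear idempotent of $V(X)$ whose action on $F(V(X))$ commutes with $\partial$. Let $t(u)$ be the trace of the matrix of $e\nabla$ in a basis of $e\cL(V(X))$. Then $t'(1)=0$.
\end{lemma}

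\begin{proof}
Complete the basis by a basis of $(1+e)\cL(V(X))$, so that $e$ is a constant matrix. The module $\cL(V(X))$ is $\Z/2\Z$-graded, with $u$ and $\nabla$ odd. The projection $\Pi$ onto its odd part satisfies $\Pi(px)=p\,\Pi x+up'x$ and $[\Pi,\nabla]=\nabla$. Writing
\begin{equation*}
\nabla=(u+1)^2\frac{d}{du}+N(u),\qquad\Pi=u\frac{d}{du}+\Gamma(u),
\end{equation*}
the last identity reads $N=uN'+(u+1)^2\Gamma'+[\Gamma,N]$. Since $N(1)=\partial$, we get
\begin{equation*}
t'(1)=\tr(eN'(1))=\tr(e\partial)+\tr(e[\Gamma(1),\partial]).
\end{equation*}
Both terms vanish, as $e$ commutes with $\partial$ and $\partial^2=0$.
\end{proof}

As $Z$ is central, $j:X\rightarrow X$ is a $Z$-map. We now relate its action on $K_Z^*(X)$ to $d_2$. Let $x\in V(X)$ be invariant, and let $\xi:V(X)\rightarrow\F$ be $\Lambda$-linear. By Lemma \ref{circle}(3), $x$ has a lift $\tilde x\in K_Z^*(X)$, and
\begin{equation*}
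j\tilde x=\tilde x+\ind(y)
\end{equation*}
for some $y$ which is well defined modulo $\omega V(X)+\sigma V(X)$. So $\xi(y)$ depends only on $x$ and $\xi$.

\begin{lemma}\label{link}
If the coefficient of $QU$ in $\xi_*(d_2x)\in H^2(\F)$ is zero, then $\xi(y)=0$.
\end{lemma}

\begin{proof}
Both constructions are natural for morphisms in $\cK_G$. Being a $d_1$-cycle, $x$ extends to a class in $K_G^*(X\wedge P_{1+})=\cK_G(DP_{1+},X)$. This morphism sends the class of a point in $V(DP_{1+})=K_*(P_1)$ to $x$. We may therefore assume that $X=DP_{1+}$ and that $x$ is the class of a point. Then $y$ can be taken even, while $d_2x$ and $QU$ are odd, so both numbers in the statement depend only on the even part of $\xi$. Taking $\xi$ even, $\xi_*(d_2x)$ is a multiple of $QU$, hence zero.

The tautological class extends $x$ over $P_1$, so $d_2x$ is represented by the boundary map $C_2\rightarrow K_*(P_1)$, whose image is the reduced homology of $P_1$. Thus $\xi_*(d_2x)=0$ means that, on reduced homology, $\xi$ is the pullback of an element of $\Hom_\Lambda(C_1,\F)=K_G^*(P_1/P_0)$. The difference between $\xi$ and this pullback is a multiple of $1\in K^0(P_1)$. It follows that $\xi$ lifts to $K_G^*(P_{1+})=\cK_G(X,S^0)$. By naturality we are reduced to $X=S^0$, where $j$ acts trivially and $y=0$.
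\end{proof}

\begin{prop}\label{vanishing}
Let $X$ be a finite $G$-spectrum, and let $\tilde e\in\cK_Z(X,X)$ be an idempotent. Suppose that the induced idempotent $e$ of $V(X)$ is $\Lambda$-linear and commutes with $\partial$, and that its image is a direct sum of modules of the form $\Omega^n\F$ and $M_{Q^k}$. Then the coefficient of $U$ in $\tr_Z(j\tilde e)$ is zero.
\end{prop}

\begin{proof}
For every finite $G$-spectrum, the Lefschetz numbers $L(j)$ and $L(j^Z)$ both equal the Euler characteristic of the fixed points of $j$, as one sees by counting cells. By (\ref{burnside}),
\begin{equation}\label{whole}
\tr_Z(j)\in\F\quad\text{for every finite $G$-spectrum.}
\end{equation}

We claim that there is a finite $G$-spectrum $W$ such that $V(W)$ is the sum of $\im e$ and a free module. Let $\tilde G$ be the cofiber of $G_+\rightarrow S^0$. Then $V(\tilde G)=\Omega^{-1}\F$, so smash powers of $\tilde G$ and of its dual realize every $\Omega^n\F$ up to free summands. The projection $G\rightarrow G/T$ gives a map $\tilde G\rightarrow\Rt^+$, which induces the injection $\F\rightarrow\Omega^{-1}\F$ representing $Q$. For the cofiber of its $k$th smash power, $V$ has cohomology $\F[Q,U]/Q^k$ in high degrees, so it is $M_{Q^k}$ up to free summands. This proves the claim.

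Adding copies of $G_+$ to $X$, and their identity to $\tilde e$, affects neither $\cL$ nor, by (\ref{whole}), the coefficient we want to compute. After doing so, there are $\Lambda$-linear maps
\begin{equation*}
f:V(W)\rightarrow V(X),\quad g:V(X)\rightarrow V(W)\quad\text{with}\quad gf=1,\ fg=e.
\end{equation*}
By Lemma \ref{circle}(3) they have lifts $f_0,g_0$ to $\cK_Z$. Put $\tilde f=\tilde ef_0$ and $\tilde g=(g_0\tilde ef_0)^{-1}g_0\tilde e$. Then $\tilde g\tilde f=1$. Also $\tilde f\tilde g=\tilde e$, because the difference is an idempotent in an ideal of square zero.

The action of $j$ on $K_Z^*(X\wedge DW)$ is conjugation, so we can write $j\tilde fj^{-1}=\tilde f+\ind(y)$. By (\ref{transfer}),
\begin{equation*}
\tr_Z(j\tilde e)=\tr_Z(\tilde gj\tilde f)=\tr_Z(j:W\rightarrow W)+U\,\xi(y),\qquad\text{where }\xi(y)=\tr(jgy).
\end{equation*}
In view of (\ref{whole}) and Lemma \ref{link}, it remains to show that the polynomial $t(u)=Q^{-2}\xi_*(d_2f)$, which has degree at most two, has no linear term. By Lemma \ref{monoidal}, $\cL$ preserves duals and traces. The central element $j\in\Lambda$ acts as the identity on $\Ext_\Lambda(\F,-)$, hence on $\cL$. So the Leibniz rule shows that $t(u)$ is the trace of the endomorphism
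\begin{equation*}
g(\nabla f+f\nabla)=g\nabla f+\nabla
\end{equation*}
of $\cL(V(W))$. Lemma \ref{residue}, applied to $e$ and to the identity of $V(W)$, gives $t'(1)=0$. In characteristic two, $t'(1)$ is the linear coefficient of $t$.
\end{proof}

\vspace{0.5cm}
\section{Pairs of spectral sequences}\label{pairs}

In this section we extract a zigzag from two spectral sequences on the same vector space. This is an ungraded variant of the standard complexes of \cite{DHST} and \cite{DHST2}, and we borrow the name \textit{snake} from \cite{Pop}. As we need a splitting in a setting not covered there, we give a proof, using the method of functorial filtrations of \cite{GP} and \cite{Rin}.

\vspace{0.3cm}
\textbf{Layers and steps. }The cycles and boundaries of a spectral sequence $(E_r,d_r)$ on $V$ form a flag. We label its layers $V_t^+/V_t^-$, from the bottom to the top, by the \textit{types}
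\begin{equation*}
t=-1,\ -2,\ \dots,\ -\infty,\ *,\ \infty,\ \dots,\ 2,\ 1.
\end{equation*}
The layer of type $-r$ is $\im d_r$, that of type $*$ is the limit, and that of type $r$ is $E_r/\ker d_r$. The differential $d_r$ identifies the layers of types $r$ and $-r$. A morphism is the same as a linear map which preserves the flags and these identifications.

A \textit{step} $N$ consists of two subspaces $N^-\subset N^+$ of $V$ with one-dimensional quotient. Its \textit{type} is the lowest $t$ such that $N^+\cap V_t^+\not\subset N^-$. Say that $(v,\xi)\in V\times V^*$ is \textit{adapted} to $(N,t)$ if
\begin{equation*}
v\in N^+\cap V_t^+,\qquad\xi(N^-+V_t^-)=0,\qquad\xi(v)=1.
\end{equation*}
Such $v$ and $\xi$ exist exactly when $t$ is the type of $N$.

If $N$ has type $t\neq*$, take the images of $N^\pm\cap V_t^+$ in the layer $t$, carry them to the layer $-t$, and take their preimages in $V_{-t}^+$. This gives a new step, the \textit{reflection} of $N$, whose quotient is canonically isomorphic to $N^+/N^-$.

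\vspace{0.3cm}
\textbf{Snakes. }A \textit{pair} is a vector space $V$ with two spectral sequences $A$ and $B$ such that $a_\infty=0$ and $\dim A_*=1$. A morphism of pairs is a morphism of both spectral sequences, and it is \textit{local} if it is non-zero on $A_*$.

Let $N_0$ be the step given by the layer $*$ of $A$. Reflect it in $B$ to get $N_1$, reflect $N_1$ in $A$ to get $N_2$, and continue alternately. Let $t_i$ be the type of $N_{i-1}$, taken for $B$ when $i$ is odd and for $A$ when $i$ is even. We stop when $t_{n+1}=*$, and call $(t_1,\dots,t_n)$ the \textit{word} of the pair.

Conversely, a word of even length defines a pair $S$, its \textit{snake}. This has a basis $x_0,\dots,x_n$, and one differential for each letter:
\begin{equation*}
d_rx_{i-1}=x_i\ \text{ if }t_i=r,\qquad d_rx_i=x_{i-1}\ \text{ if }t_i=-r,
\end{equation*}
where $d$ stands for $b$ when $i$ is odd and for $a$ when $i$ is even. The limit $A_*$ is spanned by $x_0$, and $B_*$ by $x_n$.

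\begin{lemma}\label{snake}
The word of a pair $V$ is finite and has even length, and its snake is a direct summand of $V$, with local inclusion and projection. Two pairs with local morphisms in both directions have the same word.
\end{lemma}

\begin{proof}
Call two steps separated if the larger space of one lies in the smaller space of the other. The reflections of separated steps are separated: if their types agree the inclusion is preserved, and otherwise the reflections lie in different layers. For $i>0$, the step $N_{2i}$ lies in a layer of $A$ other than $*$, so it is separated from $N_0$. Hence $N_0,N_2,N_4,\dots$ are pairwise separated, and the process stops.

Choose $(v_n,\xi_n)$ adapted to $(N_n,t_{n+1})$. Suppose that $(v_i,\xi_i)$ is adapted to $(N_i,t_{i+1})$, with $i>0$, and write $t=t_i$. Then $v_i$ and $\xi_i$ define a vector and a functional on the layer $-t$, which we carry to the layer $t$. The vector lifts to some $v_{i-1}\in N_{i-1}^+\cap V_t^+$. The functional vanishes on $N_{i-1}^-\cap V_t^+$, so it extends from $V_t^+$ to some $\xi_{i-1}\in V^*$ vanishing on $N_{i-1}^-$. Then $(v_{i-1},\xi_{i-1})$ is adapted to $(N_{i-1},t_i)$, and we continue down to $(v_0,\xi_0)$.

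Suppose that $n$ is odd. Then $N_n$ has type $*$ for $A$, so $v_n\in N_0^+$ and $\xi_n(N_0^-)=0$. By induction on $i$, the couple $(v_{n-i},\xi_{n-i})$ is adapted to $(N_i,-t_{n-i})$, so that $t_{i+1}=-t_{n-i}$. This is impossible for the middle letter. So $n$ is even.

By construction, $x_i\mapsto v_i$ and $v\mapsto\sum\xi_i(v)x_i$ are local morphisms $S\rightarrow V$ and $V\rightarrow S$. Their composite $h$ has diagonal entries $\xi_i(v_i)=1$. The steps $N_i$ of $S$ itself are preserved by $h$, they are spanned by basis vectors, and $N_i^+=N_i^-\oplus\F x_i$. Draw an arrow from $i$ to $k\neq i$ when $x_k$ occurs in $h(x_i)$. Every $k$ reached from $i$ by a non-empty path has $x_k\in N_i^-$, so there are no cycles. Hence $h$ is unitriangular in some ordering of the basis, and $S$ is a summand.

For the last statement, assume inductively that the two local morphisms respect the steps $N_i$ and are bijective on their quotients. Each of them bounds the type of the step in its target by the type of the step in its source. So the types agree, and the assumption passes to $N_{i+1}$.
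\end{proof}

\begin{defn}
For a pair $V$ with word $(t_1,\dots,t_n)$, we set $\varphi(V)=t_2+t_4+\dots+t_n\in\Z$.
\end{defn}

\begin{lemma}\label{graded}
Suppose that a pair $V$ has a $\Z$-grading for which both flags are homogeneous, each $a_r$ has degree $r$ and each $b_r$ has degree zero. If $A_*$ lies in degree $p$ and $B_*$ is concentrated in degree $q$, then $\varphi(V)=q-p$.
\end{lemma}

\begin{proof}
All the steps $N_i$ are homogeneous. The degree of the quotient is $p$ for $N_0$ and $q$ for $N_n$. From $N_{i-1}$ to $N_i$ it changes by $t_i$ if $i$ is even, and not at all if $i$ is odd.
\end{proof}

\vspace{0.5cm}
\section{Applications to homology cobordism}\label{applications}

We say that a finite pointed $G$-CW complex $X$ is \textit{of type SWF} if $X^T$ has the homotopy type of a sphere and $G$ acts freely outside $X^T$. This class contains the spaces of type SWF of \cite{Man1}, and it is closed under smash products. Since $K_T^*(X/X^T)$ is finite-dimensional, restriction to the fixed points identifies $K_T^*(X)/\text{torsion}$ with an ideal
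\begin{equation*}
(U^{m(X)})\subset K_T^*(X^T)=\F[[U]].
\end{equation*}
This defines $m(X)$. In particular $\dim A_*=1$, so that $V(X)$ is a pair, and we put $\varphi(X)=\varphi(V(X))$.

By Lemma \ref{snake}, the snake $S$ of $V(X)$ is the image of an idempotent morphism $e$. As $e$ commutes with $a_1=\sigma$ and $b_1=\omega+\sigma$, it is $\Lambda$-linear.

\begin{lemma}\label{segments}
The differentials $b_r$ with $1<r<\infty$ vanish on $S$. As a $\Lambda$-module, $S$ is a direct sum of modules of the form $\Omega^n\F$ and $M_{Q^k}$.
\end{lemma}

\begin{proof}
Cut the sequence $x_0,x_1,\dots$ at the letters different from $\pm1$. This splits the $\Lambda$-module $S$ into \textit{segments}. For finite $r$, the differential $b_r$ is natural for $\Lambda$-linear maps, so it cannot join two different segments. This proves the first claim.

Along a segment the arrows alternate between $\sigma$ and $\psi$. Since $\sigma\psi=\psi\sigma$, consecutive arrows point in opposite directions. A segment of odd dimension is therefore some $\Omega^n\F$. On a segment of dimension $2k$, the differential $Q\psi+(Q+U)\sigma$ is a square bidiagonal matrix from the sources to the targets, so the segment is $M_{Q^k}$ or $M_{(Q+U)^k}$. The latter would have $b_{k+1}\neq0$.
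\end{proof}

\vspace{0.3cm}
\textbf{Additivity. }The operator $\psi$ does not obey the Leibniz rule, so the next proof requires a change of basis.

\begin{prop}\label{additive}
If $X$ and $X'$ are of type SWF, then
\begin{equation*}
m(X\wedge X')=m(X)+m(X'),\qquad\varphi(X\wedge X')=\varphi(X)+\varphi(X').
\end{equation*}
\end{prop}

\begin{proof}
By the Leibniz rule, the limit $A_*$ for $X\wedge X'$ is the tensor product of the two limits. So the product of generators of $K_T^*/\text{torsion}$ is a generator, and $m$ is additive.

Let $S,S'$ be the two snakes, with projections $e,e'$. The map $e\otimes e'$ is $\Lambda$-linear and commutes with the $a_r$ and with $\partial$. It is thus a local idempotent of $V(X\wedge X')$, and by Lemma \ref{snake} it suffices to compute $\varphi$ for its image $S\otimes S'$. Grade $S$ and $S'$ as in Lemma \ref{graded}, with $A_*$ in degree zero. The product grading is compatible with $A$, but the first differential of $B$ is
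\begin{equation*}
\psi_0+\omega\otimes\omega,\qquad\text{where }\psi_0=\psi\otimes1+1\otimes\psi.
\end{equation*}

Let $\Pi$ be the projection onto the odd part of $V(X)$. Consider the two operators $R_1=e\Pi e$ and $R_2:x_i\mapsto i\,x_i$ on $S$. Both preserve the flag of $A$ and have commutator $a_r$ with $a_r$. Moreover $[R_1,\omega]=0$, while $[R_2,\psi]=\psi$ and so $[R_2,\omega]=\omega$. Hence $R=R_1+R_2$ is an endomorphism of $A$ with $[R,\psi]=\omega$. It follows that
\begin{equation*}
J=1+R\otimes\omega
\end{equation*}
is an involution of the spectral sequence $A$ on $S\otimes S'$, and that $J\psi_0J=\psi_0+\omega\otimes\omega$. So $J$ induces an isomorphism
\begin{equation*}
J_*:H(S,\psi)\otimes H(S',\psi)\rightarrow H(S\otimes S',\psi).
\end{equation*}
The source is $F(S)\otimes F(S')$ by Lemma \ref{segments}. Counting dimensions with Lemma \ref{monoidal}, the target is $F(S\otimes S')$. That is, $b_r$ vanishes on $S\otimes S'$ for $1<r<\infty$.

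We claim that $J_*$ is the cup product. Both maps are defined, and are natural, when $S'$ is replaced by any $\Lambda$-module $M$ with $H(M,\psi)=F(M)$. They agree for $M=\F$. They then agree for $M=\Omega^n\F$, because $Q^{|n|}$ is represented by a map between $\Omega^n\F$ and $\F$, in one direction or the other, which is bijective on $F$. Finally $F(M_{Q^k})=0$, and the claim follows from Lemma \ref{segments}.

Since $\partial$ obeys the Leibniz rule for the cup product, $J$ identifies $S\otimes S'$ with the pair in which all the differentials obey the Leibniz rule. The latter is graded, with $A_*$ in degree zero and $B_*$ in degree $\varphi(X)+\varphi(X')$. We conclude by Lemma \ref{graded}.
\end{proof}

\vspace{0.3cm}
\textbf{The congruence. }We now evaluate the trace of Proposition \ref{vanishing} in a second way, using the circle action.

\begin{prop}\label{parity}
For every space $X$ of type SWF, $m(X)\equiv\varphi(X)$ modulo $2$.
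\end{prop}

\begin{proof}
By Lemma \ref{circle}(2), the projection $e$ onto the snake lifts to $\cK_T(X,X)$. Let $\tilde e$ be the square of a lift. Its restriction to $Z$ is an idempotent, because the kernel of $\cK_Z(X,X)\rightarrow\End V(X)$ has square zero. On $K_T^*(X)/\text{torsion}$ it acts by the square of a unit, hence by $1$ modulo $U^2$. By Lemma \ref{segments} and Proposition \ref{vanishing}, it is enough to show that
\begin{equation}\label{lefschetz}
\tr_Z(j\tilde e)=1+\bigl(m(X)+|t_2|+|t_4|+\dots+|t_n|\bigr)U.
\end{equation}

Choose an isomorphism $\phi$ in $\cK_T$ from $W=X_0\vee\dots\vee X_p$ to $X$, where $X_0$ is a sphere with trivial action and $X_i$ is a suspension of $S(\C^{\ell_i})_+$ for $i>0$. Let $c:W\rightarrow W$ be the identity on $X_0$ and complex conjugation on the other summands. The maps $j$ and $c$ both invert the action of $T$. So they act semilinearly on $K_T^*(X)$ and $K_T^*(W)$ respectively, and together they act on $K_T^*(X\wedge DW)$. The image of $\phi$ under this action is a morphism of $\cK_T$, which we write as $j\phi c$; it is given by this composite both on $K_T^*$ and after restriction to $\cK_Z$. Put
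\begin{equation*}
\rho=\phi^{-1}\,\tilde e\,(j\phi c)\in\cK_T(W,W),
\end{equation*}
and let $\rho_i\in\cK_T(X_i,X_i)$ be the even parts of its diagonal entries. As odd morphisms have trace zero,
\begin{equation*}
\tr_Z(j\tilde e)=\tr_Z(\rho c)=\sum_i\tr_Z(\rho_ic).
\end{equation*}
Each $\rho_i$ is multiplication by a power series in $U$. For $i>0$ this follows from the cofibration used in Lemma \ref{circle}(1), which identifies the even part of $\cK_T(X_i,X_i)$ with $\F[U]/U^{\ell_i}$.

The series $\rho_0$ can be computed modulo torsion. The image under $\phi$ of the generator of $K_T^*(X_0)$ restricts to $U^{m(X)}g(U)$ on $X^T$ for some unit $g$, and $j$ acts on $K_T^*(X^T)$ by $U\mapsto\bar U$. So the contribution of $X_0$ is
\begin{equation*}
\frac{\bar U^{m(X)}g(\bar U)}{U^{m(X)}g(U)}\equiv\theta^{-m(X)}\equiv1+m(X)U\pmod{U^2}.
\end{equation*}

The sphere $S(\C^\ell)$ has no points fixed by $Z$, and conjugation has Lefschetz number $1-(-1)^\ell$ on it. By (\ref{burnside}), the contribution of $X_i$ for $i>0$ is $\ell_i\,\rho_i(0)\,U$. Since $c$ acts trivially on $V(W)$, the sum of the $\rho_i(0)$ with $\ell_i=\ell$ is the trace of $ej$ on the layer $\im a_\ell$. As $j$ is unipotent and commutes with $e$, this is the rank of $e$ on that layer modulo $2$. This rank is the number of letters $\pm\ell$ among $t_2,t_4,\dots,t_n$, and (\ref{lefschetz}) follows.
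\end{proof}

\vspace{0.3cm}
\textbf{The invariant. }We recall what we need about the Floer spectrum. It is a formal desuspension
\begin{equation*}
\SWF(Y,\s)=\Sigma^{-s\Rt}\,\Sigma^{-n\HH}X,
\end{equation*}
where $X$ is of type SWF, $s\in\Z$ and $n\in\mathbb{Q}$. Following \cite{Sto1}, two such objects are \textit{locally equivalent} if their numbers $n$ differ by an integer and there are stable $G$-maps between them, in both directions, which are homotopy equivalences on the $T$-fixed points. The following facts are proved in \cite{Man1}, \cite{Sto1} and \cite{Sto2}; see also \cite[Section 3]{Man3}.
\begin{itemize}
\item We have $2n\equiv\mu(Y,\s)$ modulo $2\Z$.
\item The local equivalence class of $\SWF(Y,\s)$ is an invariant of spin rational homology cobordism.
\item The spectrum of a connected sum is locally equivalent to the smash product of the spectra of the summands.
\end{itemize}

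\begin{proof}[Proof of Theorem \ref{main}]
With the notation above, define
\begin{equation*}
\nu(Y,\s)=2n-m(X)+\varphi(X).
\end{equation*}
The spheres $\mathbb{R}^+$, $\Rt^+$ and $\HH^+$ have the empty word, and $m=0$, $0$ and $2$ respectively. By Proposition \ref{additive}, the right-hand side is therefore unchanged when we suspend $X$ by one of these representations and compensate by a formal desuspension. By the same proposition it is additive under smash products.

Suppose that $X$ and $X'$ admit $G$-maps in both directions which are equivalences on the $T$-fixed points. Each of the ideals $(U^{m(X)})$ and $(U^{m(X')})$ then contains the other. So $m(X)=m(X')$, and the induced morphisms of pairs are local. By Lemma \ref{snake}, $\varphi(X)=\varphi(X')$. Hence $\nu$ depends only on the local equivalence class, and it is an additive invariant of spin rational homology cobordism.

Finally, Proposition \ref{parity} gives $\nu(Y,\s)\equiv2n\equiv\mu(Y,\s)$ modulo $2\Z$. In particular $\nu(Y,\s)$ lies in $\frac18\Z$, and it is an integer when $Y$ is an integral homology sphere.
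\end{proof}

\begin{proof}[Proof of Corollary \ref{conseq}]
The Poincar\'e sphere $P$ has $\nu(P)=-1$, by the first example in the next section. So $\Th=\Z[P]\oplus\ker\nu$, which gives (1). If $\mu(Y)=1$ then $\nu(Y)$ is a non-zero integer, and $\nu$ vanishes on torsion; this gives (2).

By \cite{GS} and \cite{Mat}, a manifold $M$ as in (3) is triangulable if and only if its Kirby-Siebenmann class lies in the image of $\mu_*:H^4(M;\Th)\rightarrow H^4(M;\Z/2\Z)$. The homomorphisms $\nu:\Th\rightarrow\Z$ and $\Z\rightarrow\Th$, $1\mapsto[P]$, both commute with the maps to $\Z/2\Z$. So this image equals that of $H^4(M;\Z)$.
\end{proof}

\vspace{0.5cm}
\section{Examples}\label{examples}

We orient Brieskorn spheres as boundaries of negative definite plumbings. The spectra in the first two examples are computed in \cite{Man1} and \cite{Man2}.

\vspace{0.3cm}
\textbf{The Poincar\'e sphere. }If $Y$ has a metric of positive scalar curvature, we can take $X=S^0$. The word is empty, and $\nu=2n$ is minus the Fr\o yshov invariant. For $P=\Sigma(2,3,5)$ we have $n=-1/2$, so that $\nu(P)=-1$.

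\vspace{0.3cm}
\textbf{The Brieskorn sphere $\Sigma(2,3,7)$. }Here $X=\tilde G$ and $n=1/2$, and $m(X)=1$. The module $V(X)=\Lambda/(\omega\sigma)$ has one generator $x$, and it is equal to its snake
\begin{equation*}
\psi x\stackrel{b_1}{\longleftarrow}x\stackrel{a_1}{\longrightarrow}\sigma x.
\end{equation*}
The word is $(-1,1)$, so $\varphi(X)=1$ and $\nu=1$. The Fr\o yshov invariant vanishes in this case, and the Rokhlin invariant is accounted for entirely by $\varphi$. On the connected sum of $k$ copies we have $\nu=k$, whereas $\alpha$, $\beta$ and $\gamma$ stay bounded \cite{Sto2}.

\vspace{0.3cm}
\textbf{Almost-rational plumbings. }For these manifolds $\beta=-\bar\mu$ (see \cite{Sto1} and \cite[Section 1.1]{DSS}), and the spectrum was determined by Dai, Sasahira and Stoffregen \cite[Theorem 1.2, Sections 2.2 and 6.2]{DSS}. One can take $s=0$, and for $X$ a chain of spheres $(\C^{k_0})^+,\dots,(\C^{k_p})^+$ in which consecutive spheres are joined by cylinders on common subspheres $(\C^{l_i})^+$, with $l_i<k_{i-1},k_i$. The element $j$ reverses the chain. The middle of the chain, which is one of the spheres or the central slice of a cylinder, is a $G$-sphere $C=(\HH^h)^+$.

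\begin{proof}[Proof of Proposition \ref{seifert}]
The quotient $X/C$ is a wedge of two pieces exchanged by $j$, so the generator of $H^1(BG;\F)$ acts by zero on its ordinary Borel cohomology. Hence all multiples of this generator in the Borel cohomology of $C$ extend to $X$, and the definition of $\beta$ in \cite{Man1} gives $\beta=2h-2n$. We must therefore show that $\varphi(X)=m(X)-2h$.

The spectral sequence $A$ is that of the two-term complex of free $\F[[U]]$-modules
\begin{equation*}
y_i\longmapsto U^{k_i-l_i}z_i+U^{k_i-l_{i+1}}z_{i+1}\qquad(z_0=z_{p+1}=0),
\end{equation*}
whose even generators $y_i$ correspond to the spheres and whose odd generators $z_i$ correspond to the cylinders. In particular $m(X)=\max k_i$. Give $y_i$ degree $-k_i$ and $z_i$ degree $-l_i$. Then $a_r$ has degree $r$, and $A_*$ lies in degree $-m(X)$. The element $j$ permutes this basis of $V(X)$ and fixes only its middle element. So $\omega$ has degree zero, and its homology is one-dimensional, in degree $-2h$. By Lemma \ref{graded}, the pair $V^\omega$ obtained from $V(X)$ by replacing $B$ with the single differential $\omega$ has $\varphi(V^\omega)=m(X)-2h$.

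It remains to compare $V^\omega$ with $V(X)$. Since $\omega$ has one-dimensional homology, $\cL(V(X))$ has rank at most one, and so $\partial=0$. By Lemma \ref{segments}, the only differential of $B$ on the snake $S$ of $V(X)$ is $\psi$. Consider the automorphism of the algebra $\Lambda$ which fixes $\sigma$ and exchanges $\omega$ and $\psi$. It acts on cohomology by $U\mapsto U+Q$, so it preserves the isomorphism classes of $\Omega^n\F$ and $M_{Q^k}$. Each segment of $S$ thus has a linear automorphism which commutes with $\sigma$ and conjugates $\psi$ to $\omega$. Passing to its diagonal blocks, we may assume that it preserves the span of the sources and the span of the targets. Each of these spans carries at most one dimension of the homology of $\sigma$, so the automorphism is the identity on $A_2$ and preserves $A$.

Hence $S$ is isomorphic to the pair obtained from it by replacing $\psi$ with $\omega$. The latter is a summand of $V^\omega$, with local inclusion and projection, and Lemma \ref{snake} gives $\varphi(X)=\varphi(V^\omega)$.
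\end{proof}

\vspace{0.5cm}
\begin{thebibliography}{DHST21}

\bibitem[AT65]{AT} S. Araki and H. Toda, \textit{Multiplicative structures in mod $q$ cohomology theories I, II}, Osaka J. Math. 2 (1965) and 3 (1966).

\bibitem[Ben91]{Ben} D. J. Benson, \textit{Representations and cohomology I}, Cambridge University Press, 1991.

\bibitem[DHST21]{DHST2} I. Dai, J. Hom, M. Stoffregen and L. Truong, \textit{More concordance homomorphisms from knot Floer homology}, Geom. Topol. 25 (2021). arXiv:1902.03333.

\bibitem[DHST23]{DHST} I. Dai, J. Hom, M. Stoffregen and L. Truong, \textit{An infinite-rank summand of the homology cobordism group}, Duke Math. J. 172 (2023). arXiv:1810.06145.

\bibitem[DS19]{DS} I. Dai and M. Stoffregen, \textit{On homology cobordism and local equivalence between plumbed manifolds}, Geom. Topol. 23 (2019). arXiv:1710.08055.

\bibitem[DSS23]{DSS} I. Dai, H. Sasahira and M. Stoffregen, \textit{Lattice homology and Seiberg-Witten Floer spectra}, arXiv:2309.01253.

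\bibitem[Fr\o02]{Fro} K. A. Fr\o yshov, \textit{Equivariant aspects of Yang-Mills Floer theory}, Topology 41 (2002).

\bibitem[GP68]{GP} I. M. Gelfand and V. A. Ponomarev, \textit{Indecomposable representations of the Lorentz group}, Russian Math. Surveys 23 (1968).

\bibitem[GS80]{GS} D. E. Galewski and R. J. Stern, \textit{Classification of simplicial triangulations of topological manifolds}, Ann. of Math. 111 (1980).

\bibitem[Lin17]{Lin1} F. Lin, \textit{$\Pin$-monopole Floer homology and the Rokhlin invariant}, arXiv:1708.07879.

\bibitem[Lin18]{Lin2} F. Lin, \textit{Non-formality in $\Pin$-monopole Floer homology}, arXiv:1809.01637.

\bibitem[LMS86]{LMS} L. G. Lewis, J. P. May and M. Steinberger, \textit{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem[Man14]{Man2} C. Manolescu, \textit{On the intersection forms of spin four-manifolds with boundary}, Math. Ann. 359 (2014).

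\bibitem[Man16]{Man1} C. Manolescu, \textit{$\Pin$-equivariant Seiberg-Witten Floer homology and the triangulation conjecture}, J. Amer. Math. Soc. 29 (2016). arXiv:1303.2354.

\bibitem[Man18]{Man3} C. Manolescu, \textit{Homology cobordism and triangulations}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018. arXiv:1803.09870.

\bibitem[Mat78]{Mat} T. Matumoto, \textit{Triangulation of manifolds}, Proc. Sympos. Pure Math. 32, Part 2, Amer. Math. Soc., 1978.

\bibitem[Neu80]{Neu} W. D. Neumann, \textit{An invariant of plumbed homology spheres}, Lecture Notes in Math. 788, Springer, 1980.

\bibitem[OS03]{OS} P. Ozsv\'ath and Z. Szab\'o, \textit{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. 173 (2003).

\bibitem[Pop23]{Pop} D. Popovi\'c, \textit{Link Floer homology splits into snake complexes and local systems}, arXiv:2306.05546.

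\bibitem[Rin75]{Rin} C. M. Ringel, \textit{The indecomposable representations of the dihedral $2$-groups}, Math. Ann. 214 (1975).

\bibitem[RS65]{RS} M. Rothenberg and N. E. Steenrod, \textit{The cohomology of classifying spaces of $H$-spaces}, Bull. Amer. Math. Soc. 71 (1965).

\bibitem[Sie80]{Sie} L. Siebenmann, \textit{On vanishing of the Rohlin invariant and nonfinitely amphicheiral homology $3$-spheres}, Lecture Notes in Math. 788, Springer, 1980.

\bibitem[Sto17]{Sto2} M. Stoffregen, \textit{Manolescu invariants of connected sums}, Proc. Lond. Math. Soc. 115 (2017). arXiv:1510.01286.

\bibitem[Sto20]{Sto1} M. Stoffregen, \textit{$\Pin$-equivariant Seiberg-Witten Floer homology of Seifert fibrations}, Compos. Math. 156 (2020). arXiv:1505.03234.

\bibitem[W\"ur91]{Wur} U. W\"urgler, \textit{Morava $K$-theories: a survey}, Lecture Notes in Math. 1474, Springer, 1991.

\end{thebibliography}

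\end{document}
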